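\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\mc}{\mathcal}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title[Failure of spectral mapping]{Failure of spectral mapping for the linearized Euler equations in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

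\begin{abstract}
We construct real-analytic steady Euler flows between two eccentric cylinders for which the spectrum of the linearized operator lies in an arbitrarily thin strip around the imaginary axis, although the generated group grows at least like $e^t$. With linear friction these flows become spectrally stable but remain nonlinearly unstable. The proof combines separation of the axial variable with a complex deformation of the streamlines.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $u$ be a smooth steady solution of the incompressible Euler equations
\begin{equation}
\label{eq:euler}
\partial_t u+u\cdot\nabla u+\nabla P=0,\qquad \div u=0
\end{equation}
in a compact three-dimensional container $M$, with $u$ tangent to $\partial M$. Infinitesimal perturbations of $u$ evolve by $\partial_tv=Lv$, where
\begin{equation}
\label{eq:L}
Lv:=-\P(u\cdot\nabla v+v\cdot\nabla u).
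\end{equation}
Here $\P$ is the orthogonal projection in $L^2(M;\C^3)$ whose kernel consists of the gradients. Its range $X^0$ is the space of divergence-free fields tangent to $\partial M$. We put $X^N:=X^0\cap H^N(M;\C^3)$. On each $X^N$ the closure of $L$ generates a strongly continuous group $\{S(t):t\in\R\}$, and
\[
s(L):=\sup\{\Re\lambda:\lambda\in\sigma(L)\}\ \leq\ \omega(L):=\lim_{t\to\infty}\tfrac1t\log\|S(t)\|.
\]
The spectral method in hydrodynamic stability computes the left-hand side in order to learn the right-hand side. Latushkin and Vishik \cite{LatVis03} proved that the two agree in the energy space for periodic flows in two dimensions, and they obtained partial results in three dimensions. As far as we know, the three-dimensional problem has remained open.

Donninger and Sch\"orkhuber \cite{DonSch15} asked whether the spectrum determines the growth for Ornstein-Uhlenbeck operators with a radial potential. They gave a positive answer by separating variables and estimating the resolvent uniformly in the angular momentum. They also raised the broader concern that spectral mapping can fail in natural problems, as it does for Renardy's perturbed wave equation \cite{Ren94}. We show that it fails for the Euler equations themselves, and by an arbitrarily large factor.

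Our container is $M=\overline D\times(\R/\ell\Z)$, where $D\subset\R^2$ is the region between two circles. This is the Taylor-Couette geometry with slightly eccentric cylinders.

\begin{theorem}[Failure of spectral mapping for the Euler equations]
\label{thm:main}
Let $\delta>0$. There exist a region $D$ between two circles, a period $\ell>0$, and a planar real-analytic steady Euler flow $U$ on $\overline D$ without stagnation points such that the following holds. Let $N\in\N_0$ and let $c\in\R$ be sufficiently large, depending on $N$. Then the linearization at the steady flow $u=U+ce_3$ satisfies, on $X^N$,
\[
\sigma(L)\subset\{\lambda\in\C:|\Re\lambda|\leq\delta\}
\qquad\text{and}\qquad
\|S(t)\|\geq e^{t}\quad\text{for all }t\geq0.
\]
In particular, $s(L)\leq\delta$ while $\omega(L)\geq1$.
\end{theorem}

\subsection{Remarks}
The constant $c$ only selects a Galilean frame. The core of the theorem does not depend on the frame: the restriction of $L$ to any single axial wave number has its spectrum in the strip $|\Re\lambda|\leq\delta$. A complete normal mode analysis therefore misses the true growth rate. For $c=0$ the operator $L$ has a spectral point of real part $1$ that belongs to none of these restrictions. For large $c$ this point disappears. Thus the spectral bound, unlike the growth bound, is not Galilean invariant.

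The gap between $s(L)$ and $\omega(L)$ has a nonlinear consequence. Consider the Euler equations with linear friction and a steady force,
\begin{equation}
\label{eq:damped}
\partial_t\tilde u+\tilde u\cdot\nabla\tilde u+\nabla P=-\tfrac12\tilde u+f,\qquad\div\tilde u=0,
\end{equation}
with $\tilde u$ tangent to $\partial M$.

\begin{theorem}
\label{thm:nonlinear}
Let $N\geq3$, let $u$ be the flow from Theorem \ref{thm:main} with $\delta=\frac14$, and set $f=\frac12u$. Then $u$ is a steady solution of \eqref{eq:damped}, and the spectrum of the linearization on $X^N$ lies in $\{\Re\lambda\leq-\frac14\}$. Nevertheless, for every $\eta>0$ there is a smooth solution $\tilde u$ of \eqref{eq:damped} with
\[
\|\tilde u(0)-u\|_{H^N}\leq\eta
\qquad\text{and}\qquad
\|\tilde u(t)-u\|_{H^N}>1\quad\text{for some }t\geq0.
\]
\end{theorem}

Two questions are not settled here. The construction uses the walls and a short period $\ell$, so it gives no example on a three-dimensional torus. Also, we do not know whether $s(L)=0<\omega(L)$ can occur without friction.

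\subsection{Further discussion and related work}
Unequal spectral and growth bounds in Hilbert space occur in Zabczyk's example \cite{Zab75}, in Renardy's wave equation \cite{Ren94}, and for certain damped wave equations \cite{Leb96}. In those examples the coefficients can be prescribed freely. In \eqref{eq:L} all coefficients come from one solution of the steady Euler equations.

On the torus, the essential spectral radius of $S(t)$ is given by a Lyapunov exponent of the geometric optics system \cite{Vis96}. This sharpens the instability criteria in \cite{FriVis91,LifHam91}. The essential spectrum of $L$ is known in two dimensions \cite{ShvLat03}, and there are detailed results in Sobolev spaces of high order for flows with exponential stretching \cite{Shv06}. See \cite{ShvFri05} for a survey. Our flows have no exponential stretching.

The lower bound in Theorem \ref{thm:main} is an instance of the geometric optics criterion. It comes from a subharmonic resonance of the kind known for eccentric discs \cite{Pap05} and vortex rings \cite{HatFuk03}. The new part is the upper bound on the spectrum. It contrasts with Bayly's asymptotic construction of normal modes from short-wave instabilities of centrifugal type \cite{Bay88}.

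Several ideas in the proof are borrowed. Deforming a contour around a critical layer is classical in hydrodynamics \cite{Lin55}, and we implement it by the distortion argument of \cite{AguCom71,Hun86}. The principle that analyticity can keep eigenvalues a fixed distance away from the boundary of the semiclassical pseudospectrum is taken from Dencker, Sj\"ostrand, and Zworski \cite{DenSjoZwo04}, although we do not use their theorems.

\subsection{Notation}
We write $\T=\R/2\pi\Z$, equipped with normalized measure, and $\langle k\rangle=\sqrt{1+k^2}$. Inner products are denoted by $(\cdot|\cdot)$, and the norm of a function without a subscript is its $L^2$-norm. We use $\|v\|_{H^N}^2=\sum_{|\alpha|\leq N}\|\partial^\alpha v\|^2$. Planar vector fields are regarded as fields on $M$ with vanishing third component. Constants $C$ may change from line to line.

\section{Preliminaries}

\noindent In this section $\psi\in C^\infty(\overline D)$ has no critical points, is constant on each boundary circle, and is larger on the outer one. We assume that $\zeta:=\Delta\psi$ is a function of $\psi$. Then $U=(-\partial_2\psi,\partial_1\psi,0)$ and $u=U+ce_3$ are steady solutions of \eqref{eq:euler}. Each level set $\{\psi=a\}$ is a periodic orbit of $U$, whose period we call $2\pi/\Omega(a)$. Measuring time from a transversal curve gives an angle $\theta\in\T$ such that $U=\Omega(a)\partial_\theta$ in the coordinates $(a,\theta,x_3)$.

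We use two standard elliptic facts \cite{Sch95}. The projection $\P$ is bounded on $H^N$. Moreover, every $v\in X^0$ with $\curl v\in H^N$ belongs to $H^{N+1}$, and
\begin{equation}
\label{eq:divcurl}
\|v\|_{H^{N+1}}\leq C_N\big(\|\curl v\|_{H^N}+\|v\|\big).
\end{equation}

\subsection{Generation of the group}
Let $(\mc L_Uv)_i:=\sum_j(U_j\partial_jv_i+v_j\partial_iU_j)$ be the Lie derivative of $v$, viewed as a one-form. Since
\begin{equation}
\label{eq:Lie}
U\cdot\nabla v+v\cdot\nabla U=\mc L_Uv+\zeta e_3\times v,
\end{equation}
we have
\[
L=A-c\partial_3,\qquad A:=T+B,\qquad T:=-\P\mc L_U,\qquad Bv:=-\P(\zeta e_3\times v).
\]

\begin{lemma}
\label{lem:gen}
The closures of $T$, $A$, and $L$, initially defined on $X^{N+1}$, generate strongly continuous groups on $X^N$. The operator $S(t)$ is the composition of $e^{tA}$ with a translation in $x_3$. For $\Re\lambda>0$ we have
\begin{equation}
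\label{eq:resT}
(\lambda-T)^{-1}\P=\P(\lambda+\mc L_U)^{-1},
\end{equation}
and $(\lambda-T)^{-1}$ is bounded on $X^N$ uniformly in $\Re\lambda\geq\delta$, for each $\delta>0$.
\end{lemma}

\begin{proof}
The flow of $U$ is $\varphi_t(a,\theta,x_3)=(a,\theta+t\Omega(a),x_3)$. Hence the pullback $\varphi_{-t}^*=e^{-t\mc L_U}$ of one-forms has norm at most $C_N\langle t\rangle^{N+1}$ on $H^N$. It maps gradients to gradients, so $\P\varphi_{-t}^*\P=\P\varphi_{-t}^*$. Thus $\P\varphi_{-t}^*$ is a strongly continuous group of polynomial growth on $X^N$. Its generator agrees with $T$ on $X^{N+1}$, which is dense and invariant and therefore a core. The Laplace transform gives the assertions about the resolvent. Finally, $B$ is bounded on every $X^N$, and both $T$ and $B$ commute with translations in $x_3$.
\end{proof}

\subsection{Axial decomposition of the resolvent}
The space $X^N$ is the orthogonal sum of the invariant subspaces $X^N_k$ of fields $e^{\I kx_3}\hat v(x_1,x_2)$, where $k\in\frac{2\pi}{\ell}\Z$. Let $A_k$ be the restriction of $A$ to $X_k^N$. As an operator acting on $\hat v$, it is defined for every real $k$ and does not depend on $\ell$. We have
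\begin{equation}
\label{eq:sum}
\lambda-L=\bigoplus_k(\lambda+\I ck-A_k).
\end{equation}

\begin{lemma}
\label{lem:sector}
Fix $\ell,\delta>0$ and $N\in\N_0$. There is a constant $C_*$ such that the following holds on $X_k^N$ for all $k\in\frac{2\pi}{\ell}\Z$ and $\Re\lambda\geq\delta$.
\begin{enumerate}
\item The operator $\lambda-A_k$ is invertible if it is injective.
\item If $|\lambda|\geq C_*\langle k\rangle$, then $\lambda-A_k$ is invertible and $\|(\lambda-A_k)^{-1}\|\leq C_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v\in X_k^N$ we have $\curl Bv=\I k\zeta v-(v\cdot\nabla\zeta)e_3$. By \eqref{eq:divcurl},
\[
\|Bv\|_{H^{N+1}}\leq C\langle k\rangle\|v\|_{H^N}.
\]
So $B$ is compact on $X_k^N$, and (1) follows from
\[
\lambda-A_k=(\lambda-T)\big[1-(\lambda-T)^{-1}B\big].
\]
The same estimate gives $\|TB\|\leq C\langle k\rangle$ on $X_k^N$. Since $\lambda(\lambda-T)^{-1}B=B+(\lambda-T)^{-1}TB$, we obtain $\|(\lambda-T)^{-1}B\|\leq C\langle k\rangle/|\lambda|$. A Neumann series proves (2).
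\end{proof}

Everything else follows from the next statement.

\begin{theorem}
\label{thm:modes}
Let $\delta>0$. There exist $D$ and a real-analytic $\psi$ as above, both symmetric under $x_2\mapsto-x_2$, a number $k_0>0$, and $\lambda_*\in\C$ with $\Re\lambda_*=1$ such that:
\begin{enumerate}
\item If $k=0$ or $|k|\geq k_0$, then $A_k$ has no eigenvalue on $X_k^0$ with $\Re\lambda\geq\delta$.
\item For every $\alpha>0$ there is a nonzero $b\in C_c^\infty(D;\C^2)$ with
\[
\|\lambda_*b+U\cdot\nabla b+b\cdot\nabla U\|\leq\alpha\|b\|.
\]
\end{enumerate}
\end{theorem}

\subsection{Reduction of Theorems \ref{thm:main} and \ref{thm:nonlinear} to Theorem \ref{thm:modes}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\ell\leq2\pi/k_0$ and $c>C_*$, and fix $\lambda$ with $\Re\lambda\geq\delta$. Every summand in \eqref{eq:sum} is invertible, by Theorem \ref{thm:modes}(1) and Lemma \ref{lem:sector}(1). For all but finitely many $k$ we have $|\lambda+\I ck|\geq C_*\langle k\rangle$. The inverses are therefore bounded uniformly in $k$, and $\lambda\notin\sigma(L)$. The isometry $x\mapsto(x_1,-x_2,-x_3)$ of $M$ maps $u$ to $-u$. Hence $\sigma(L)=-\sigma(L)$, and the spectrum lies in the stated strip.

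For the lower bound take $b$ from Theorem \ref{thm:modes}(2) and set
\[
v_k:=e^{\I kx_3}\big(b,\tfrac{\I}{k}\div b\big)\in X_k^N.
\]
As $k\to\infty$ we have
\[
\|(\lambda_*-A)v_k\|\leq(\alpha+o(1))\|v_k\|,\qquad
\|v_k\|_{H^N}=(1+o(1))k^N\|v_k\|.
\]
Duhamel's formula for $e^{tA}v_k-e^{\lambda_*t}v_k$ now gives
\begin{equation}
\label{eq:growth}
\|S(t)v_k\|=\|e^{tA}v_k\|\geq\big(e^t-C_t\alpha-o(1)\big)\|v_k\|,
\end{equation}
with $C_t$ independent of $\alpha$. Also $\|S(t)v_k\|_{H^N}\geq k^N\|S(t)v_k\|$. Letting first $k\to\infty$ and then $\alpha\to0$, we find $\|S(t)\|\geq e^t$ on $X^N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonlinear}]
The perturbation $v=\tilde u-u$ satisfies
\[
\partial_tv=(L-\tfrac12)v-\P(v\cdot\nabla v),
\]
so the spectral assertion follows from Theorem \ref{thm:main}. By the standard local theory \cite{Tem75}, which is unaffected by the friction term, smooth data give a smooth solution that continues as long as its $H^N$-norm stays bounded.

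Choose $t_1>0$ with $\eta e^{t_1/2}\geq8$. By \eqref{eq:growth} we can fix $b$ so that $\|S(t_1)v_k\|\geq\frac12e^{t_1}\|v_k\|$ for large $k$. Normalize $\|v_k\|_{H^N}=\eta$ and take $v(0)=\Re v_k$. Suppose that $\|v(t)\|_{H^N}\leq1$ on the whole interval of existence, for all large $k$. Then these solutions are global. The energy estimate gives $\|v(t)\|\leq Ck^{-N}$ on $[0,t_1]$. Since $N>\frac52$, interpolation shows that $\|\nabla v(t)\|_{L^\infty}\to0$ uniformly on $[0,t_1]$ as $k\to\infty$. Therefore
\[
v(t_1)=e^{-t_1/2}S(t_1)\Re v_k+o(k^{-N})\quad\text{in }L^2.
\]
The component of $\Re v_k$ in $X_k^0$ is $\frac12v_k$. Projecting onto $X^0_k$ yields
\[
\|v(t_1)\|_{H^N}\geq\tfrac14\eta e^{t_1/2}-o(1)\geq2-o(1),
\]
which is a contradiction.
\end{proof}

\section{A nontechnical outline of the construction}

\noindent This section explains the mechanism behind Theorem \ref{thm:modes}. It is heuristic, and the proofs do not depend on it.

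\subsection{Short waves}
Consider a perturbation with phase $k(x_3+\xi\psi)$, where $k$ is large. On the streamline $\psi=a$ its amplitude obeys a Hill equation with Floquet multipliers $e^{\pm2\pi\I\mu(a,\xi)}$. The corresponding local growth rates $\lambda$ are given by
\begin{equation}
\label{eq:out}
\I\lambda=\Omega(a)\big(m\pm\mu(a,\xi)\big),\qquad m\in\Z.
\end{equation}
We start from a circular flow with $0\leq\mu\leq\frac12$, tuned so that $\mu=\frac12$ at exactly one point $(a,\xi)=(a_*,0)$. An eccentricity of size $\eps$ then causes a parametric resonance at this point, with growth rate comparable to $\eps$. This gives the second part of Theorem \ref{thm:modes}.

\subsection{Why the eigenvalues lag behind}
The unstable multiplier is negative. Its frequencies are thus $\Omega(a)(m+\frac12)$, and for no value of $m$ are they the same on neighboring streamlines. As a result, $\xi$ drifts at a speed of order $1/k$ or more, and the wave eventually leaves the resonance. For fixed $t$ and $k\to\infty$ the drift can be ignored, which is why the norm of $S(t)$ detects the resonance. An eigenvalue describes the opposite limit, with $k$ fixed and $t\to\infty$. In that limit the wave spends only a small fraction of its time in resonance.

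\subsection{Complex deformation}
To exploit the drift, we replace $a$ by $s+\I h(s)$ with $h\geq0$. The eigenvalues do not change, but the right-hand side of \eqref{eq:out} does. Any limit of eigenvalues as $|k|\to\infty$ must satisfy \eqref{eq:out} somewhere on \emph{every} such contour. For each $\lambda$ with $\Re\lambda\geq\delta\eps$ we find a contour on which it does not.

We let the vorticity vanish at the walls, so that no boundary modes need to be considered. The parameters are chosen in the following order: the circular flow, then $\eps$, then $\ell$, and finally $c$.

\section{Construction of the steady flow}

\noindent Let $R$ be large, $\eps$ small, and $\beta\in[\frac1{10},\frac17]$. We parametrize $\overline D$ by
\begin{equation}
\label{eq:param}
x_1+\I x_2=\frac{Rre^{\I\vartheta}}{1-\eps re^{\I\vartheta}},\qquad r=e^{y/R},\qquad(y,\vartheta)\in[-1,1]\times\T.
\end{equation}
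As a M\"obius image of an annulus, $D$ is bounded by two circles. We look for a solution of
\[
\Delta\psi=\zeta(\psi),\qquad\zeta(a):=\frac{\beta}{R}(1-a^2),\qquad\psi|_{y=\pm1}=\pm1.
\]
In the coordinates \eqref{eq:param} the equation becomes
\begin{equation}
\label{eq:psi}
\psi_{yy}+R^{-2}\psi_{\vartheta\vartheta}=\frac{\beta r^2(1-\psi^2)}{R(1-2\eps r\cos\vartheta+\eps^2r^2)^2}.
\end{equation}
Let $V=|U|$ be the speed and $\kappa=\div(\nabla\psi/|\nabla\psi|)$ the curvature of the streamlines. On these quantities and on $\psi$ and $\Omega$, a subscript $0$ refers to $\eps=0$.

\subsection{The circular flow}

\begin{lemma}
\label{lem:circ}
For all large $R$ there is $\beta\in[\frac1{10},\frac17]$ such that the problem with $\eps=0$ has a solution $\psi_0(y)=y+O(R^{-1})$ with the following properties. As functions of $a=\psi_0\in[-1,1]$,
\begin{equation}
\label{eq:circ}
\begin{gathered}
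V_0=1+O(R^{-1}),\qquad R\Omega_0=1+O(R^{-1}),\\
-\tfrac12R^2\Omega_0'=1-\tfrac\beta2(1-a^2)+O(R^{-1}).
\end{gathered}
\end{equation}
All error terms can be differentiated. Moreover,
\[
\rho(a):=\sqrt{2\zeta(a)/\Omega_0(a)}
\]
has maximum $\frac12$, attained at a single point $a_*\in(-1,1)$.
\end{lemma}

\begin{proof}
For $\eps=0$ and $\psi=\psi(y)$, Eq.~\eqref{eq:psi} depends analytically on $(R^{-1},\beta)$ and reduces to $\psi''=0$ at $R^{-1}=0$. The implicit function theorem gives $\psi_0$. We have $V_0=r^{-1}\partial_y\psi_0$ and $\Omega_0=V_0/(Rr)$, so \eqref{eq:circ} follows from the equation. Finally, $\rho^2=2\beta(1-a^2)+O(R^{-1})$ is strictly concave and vanishes at $a=\pm1$. Its maximum is continuous in $\beta$, less than $\frac14$ for $\beta=\frac1{10}$, and greater than $\frac14$ for $\beta=\frac17$.
\end{proof}

We fix $R$ and $\beta$, with $R$ large enough for Lemma \ref{lem:eccentric} below and for the inequalities \eqref{eq:numbers} in the appendix. Note that $\Omega_0>0$, $\Omega_0'<0$, and $\kappa_0=\Omega_0/V_0$.

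\subsection{The eccentric flow}

\begin{lemma}
\label{lem:eccentric}
For small $\eps$ the boundary value problem has a solution $\psi$ that is even in $\vartheta$ and has no critical points. With the normalization $\theta=0$ on $\vartheta=0$, the map $(a,\theta,\eps)\mapsto(x_1,x_2)$ and the function $\Omega$ are real-analytic near $[-1,1]\times\T\times\{0\}$. On the streamline $a=a_*$ we have
\begin{equation}
\label{eq:first}
\begin{gathered}
V=V_0(1-\eps b_*\cos\theta)+O(\eps^2),\\
\kappa=\kappa_0+O(\eps^2),\qquad\Omega=\Omega_0+O(\eps^2),
\end{gathered}
\end{equation}
with a constant $b_*=2+O(R^{-1})>0$.
\end{lemma}

\begin{proof}
The linearization of \eqref{eq:psi} at $\psi_0$ is $\partial_y^2+R^{-2}\partial_\vartheta^2+O(R^{-1})$ with Dirichlet conditions. It is invertible by the Poincar\'e inequality in $y$. The implicit function theorem in complex H\"older spaces gives a locally unique solution, holomorphic in $\eps$. It is even in $\vartheta$, and real for real $\eps$.

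This solution is harmonic in $(\Re\eps,\Im\eps)$. It therefore satisfies an analytic semilinear elliptic system in the four variables $(y,\vartheta,\Re\eps,\Im\eps)$, with constant Dirichlet data at $y=\pm1$. Classical solutions of such systems are analytic up to the boundary \cite{Mor58}. Since $\psi_y>0$, the period and the angle variable are analytic as well.

We have $\psi=\psi_0+\eps\psi_1(y)\cos\vartheta+O(\eps^2)$, where
\[
\psi_1''-R^{-2}\psi_1+\tfrac{2\beta}{R}r^2\psi_0\psi_1=\tfrac{4\beta}{R}r^3(1-\psi_0^2),\qquad\psi_1(\pm1)=0.
\]
Hence $\psi_1=O(R^{-1})$ in $C^2$. On the streamline $a=a_*$ the first variation of $y$ is $-(\psi_1/\psi_0')\cos\vartheta$, and $\theta=\vartheta+O(\eps)$. Inserting this into
\[
V=r^{-1}(1-2\eps r\cos\vartheta+\eps^2r^2)\big(\psi_y^2+R^{-2}\psi_\vartheta^2\big)^{1/2}
\]
gives the expansion of $V$. By \eqref{eq:param}, the first-order normal displacement of this streamline is a multiple of $\cos\vartheta$. Such a displacement is a translation of the circle, so it does not change the curvature. Finally, $\Omega$ is even in $\eps$ by the symmetry $(\eps,\vartheta)\mapsto(-\eps,\vartheta+\pi)$.
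\end{proof}

From now on $\eps>0$ is small. The coefficients that appear below extend holomorphically in $a$ to a complex neighborhood of $[-1,1]$ that does not depend on $\eps$. We use the same symbols for the extensions.

\section{The reduced eigenvalue problem}

\subsection{Streamline coordinates}
In the coordinates $(a,\theta,x_3)$ the volume form is $\Omega^{-1}da\wedge d\theta\wedge dx_3$. Let $G$ be $\Omega$ times the matrix of the Euclidean metric. Then $G_{13}=G_{23}=0$ and
\begin{equation}
\label{eq:G}
G_{11}G_{22}-G_{12}^2=1,\qquad G_{22}=V^2/\Omega,\qquad G_{33}=\Omega.
\end{equation}
We represent $v\in X_k^0$ by $w=(w^1,w^2,w^3)$, where
\[
v=e^{\I kx_3}\,\Omega\,(w^1\partial_a+w^2\partial_\theta+w^3\partial_3).
\]
The associated one-form has components $e^{\I kx_3}Gw$. The space $X_k^0$ corresponds to
\[
\mc H_k:=\big\{w\in L^2((-1,1)\times\T;\C^3):\ \partial_aw^1+\partial_\theta w^2+\I kw^3=0,\ w^1|_{a=\pm1}=0\big\}.
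\]
More precisely, $\mc H_k$ is the orthogonal complement of the fields $(\partial_a\phi,\partial_\theta\phi,\I k\phi)$ with $\phi\in H^1$. Let $\Pi_k$ be the orthogonal projection onto $\mc H_k$. Neither $\mc H_k$ nor $\Pi_k$ involves the metric.

Put $\Lambda:=\lambda+\Omega(a)\partial_\theta$. Whenever $\Lambda$ is invertible on $L^2(\T)$, define operators on $L^2(\T;\C^3)$ by
\begin{equation}
\label{eq:K}
\begin{aligned}
K(a,\lambda)W&:=\zeta(a)\big(-\Lambda^{-1}W^2-\Omega'(a)\Lambda^{-2}W^1,\ \Lambda^{-1}W^1,\ 0\big),\\
E(a,\lambda)&:=G(a,\cdot)+K(a,\lambda).
\end{aligned}
\end{equation}
They act on functions of $(a,\theta)$ pointwise in $a$.

\begin{lemma}
\label{lem:BS}
If $\lambda$ is an eigenvalue of $A_k$ with $\Re\lambda>0$, then $\Pi_kE(\cdot,\lambda)w=0$ for some nonzero $w\in\mc H_k$.
\end{lemma}

\begin{proof}
By \eqref{eq:resT}, an eigenfunction satisfies $\P[v+(\lambda+\mc L_U)^{-1}(\zeta e_3\times v)]=0$. Omitting the factor $e^{\I kx_3}$, the one-form associated with $\zeta e_3\times v$ has components $\zeta(-w^2,w^1,0)$. On the components of a one-form $\alpha$ we have
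\begin{equation}
\label{eq:Liecoord}
(\lambda+\mc L_U)\alpha=(\Lambda\alpha_1+\Omega'\alpha_2,\ \Lambda\alpha_2,\ \Lambda\alpha_3).
\end{equation}
Inverting this triangular operator shows that the expression in square brackets has components $Ew$. It is a gradient, so $\Pi_kEw=0$.
\end{proof}

\subsection{The Hill equation}
The following lemma relates $E$ to the equation
\begin{equation}
\label{eq:Hill}
\partial_\theta\big[(V^{-2}+\xi^2)\partial_\theta Y\big]+\frac{2\zeta\kappa}{\Omega^2V}\,Y=0,
\end{equation}
in which $a$ and $\xi$ are parameters.

\begin{lemma}
\label{lem:Hill}
Let $a,\xi,\lambda$ be complex numbers such that $\Lambda$ is invertible and $V^{-2}+\xi^2$ has no zeros. There is a nonzero $W\in L^2(\T;\C^3)$ with
\begin{equation}
\label{eq:symbol}
\xi W^1+W^3=0,\qquad E(a,\lambda)W\text{ pointwise a multiple of }(\xi,0,1)
\end{equation}
if and only if $e^{2\pi\lambda/\Omega(a)}$ is a Floquet multiplier of \eqref{eq:Hill}. Any such $W$ is smooth.
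\end{lemma}

\begin{proof}
After elimination of $W^3$, condition \eqref{eq:symbol} reads
\begin{align*}
(G_{11}+\Omega\xi^2)W^1+G_{12}W^2-\zeta\Lambda^{-1}W^2-\zeta\Omega'\Lambda^{-2}W^1&=0,\\
G_{12}W^1+G_{22}W^2+\zeta\Lambda^{-1}W^1&=0.
\end{align*}
Set $y=\Lambda^{-1}W^1$ and $F=G_{12}/G_{22}$. By \eqref{eq:G}, the second equation says that $W^2=-F\Lambda y-\zeta\Omega V^{-2}y$. We insert this into the first equation and apply $\Lambda$. The result is
\begin{equation}
\label{eq:preHill}
\Omega\Lambda\big[(V^{-2}+\xi^2)\Lambda y\big]+\zeta\big(\zeta\Omega V^{-2}-\Omega'-\Omega\partial_\theta F\big)y=0.
\end{equation}
For real $a$ we have $\nabla\psi/V^2=\partial_a-F\partial_\theta$. Computing the divergence of this field in streamline coordinates and in Cartesian coordinates gives
\[
-\frac{\Omega'}{\Omega}-\partial_\theta F=\frac{2\kappa}{V}-\frac{\zeta}{V^2}.
\]
By analyticity this also holds for complex $a$. So the last bracket in \eqref{eq:preHill} equals $2\Omega\kappa/V$, and \eqref{eq:preHill} states that $Y=e^{\lambda\theta/\Omega}y$ solves \eqref{eq:Hill}. Each step is reversible, and $W=0$ exactly when $y=0$.
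\end{proof}

\subsection{The parametric resonance}

\begin{proposition}
\label{prop:res}
There is $c_*>0$ such that, for all small $\eps>0$, assertion (2) of Theorem \ref{thm:modes} holds for some $\lambda_*$ with $\Re\lambda_*\geq c_*\eps$.
\end{proposition}

\begin{proof}
Take $a=a_*$ and $\xi=0$, and put $Z=2V_0^2V^{-2}\partial_\theta Y$. By \eqref{eq:first} and $\rho(a_*)=\frac12$, Eq.~\eqref{eq:Hill} becomes
\[
\partial_\theta\begin{pmatrix}Y\\Z\end{pmatrix}
=\Big[\tfrac12J-\tfrac14\eps b_*\cos\theta\,(J+3\Sigma)+O(\eps^2)\Big]\begin{pmatrix}Y\\Z\end{pmatrix},
\]
where $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $\Sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. We have $e^{-\theta J/2}\Sigma e^{\theta J/2}=\Sigma e^{\theta J}$ and $\int_0^{2\pi}\cos\theta\,e^{\theta J}d\theta=\pi$. The monodromy matrix is therefore
\[
-1+\tfrac{3\pi}{4}b_*\eps\,\Sigma+O(\eps^2).
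\]
It has an eigenvalue $-1-\frac{3\pi}4b_*\eps+O(\eps^2)$, which we write as $e^{2\pi\lambda_*/\Omega(a_*)}$. Then $\Re\lambda_*=\frac38b_*\Omega_0(a_*)\eps+O(\eps^2)$.

Lemma \ref{lem:Hill} gives a smooth nonzero $W$ with $W^3=0$ and $E(a_*,\lambda_*)W=0$. Let $\tilde b=\Omega(W^1(\theta)\partial_a+W^2(\theta)\partial_\theta)$. Applying \eqref{eq:Liecoord} to $EW=0$ and using \eqref{eq:Lie}, we see that $\lambda_*\tilde b+U\cdot\nabla\tilde b+\tilde b\cdot\nabla U$ vanishes on $\{a=a_*\}$. Multiplication by a function of $a$ commutes with $U\cdot\nabla$. So we may take $b=\chi(j(a-a_*))\tilde b$, with a nonzero $\chi\in C_c^\infty(\R)$ and $j$ large.
\end{proof}

\subsection{Complex deformation}
Complex conjugation exchanges $A_k$ and $A_{-k}$. It thus suffices to study eigenvalues in the quadrant
\[
\mc Q:=\{\lambda\in\C:\Re\lambda>0,\ \Im\lambda\leq0\}.
\]
For $\gamma:[-1,1]\to\C$ close to the identity in $C^1$, put $Q=\operatorname{diag}(1,1/\gamma',1/\gamma')$ and
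\[
E_\gamma(s,\lambda):=\gamma'(s)\,Q(s)E(\gamma(s),\lambda)Q(s)=G_\gamma(s)+K_\gamma(s,\lambda).
\]
The matrix $G$ is positive definite for real $a$, and $\Omega_0>0>\Omega_0'$. Hence there are $h_0,c_0>0$, independent of $\eps$, such that
\begin{equation}
\label{eq:accretive}
\Re(G_\gamma(s)W|W)\geq c_0\|W\|^2
\end{equation}
whenever $\|\gamma-\mathrm{id}\|_{C^1}\leq2h_0$, and
\begin{equation}
\label{eq:ImOmega}
\Re\Omega(s+\I t)\geq c_0,\qquad\Im\Omega(s+\I t)\leq-c_0t,\qquad\Re V(s+\I t,\theta)^{-2}>0
\end{equation}
for $|s|\leq1$ and $0\leq t\leq h_0$. We take $h_0<\frac12$.

\begin{definition}
A contour is \emph{admissible} if it has the form $\gamma(s)=s+\I h(s)$ with $h\in C_c^\infty(-1,1)$, $h\geq0$, and $\|h\|_{C^1}\leq h_0$.
\end{definition}

For an admissible contour and $\lambda\in\mc Q$, Eq.~\eqref{eq:ImOmega} gives
\begin{equation}
\label{eq:denom}
|\lambda+\I m\Omega(\gamma(s))|\geq
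\begin{cases}
\Re\lambda+c_0mh(s),&m\geq0,\\
c_0|m|,&m<0.
\end{cases}
\end{equation}
The first bound comes from the real part and the second from the imaginary part. For fixed $\lambda$ the left-hand side is also comparable to $|m|$ when $|m|$ is large. Hence $K_\gamma(s,\lambda)$ is compact on $L^2(\T;\C^3)$ and norm continuous in $(s,\lambda)$. It vanishes at $s=\pm1$ because $\zeta$ does.

\begin{lemma}
\label{lem:deform}
Let $\lambda\in\mc Q$ be an eigenvalue of $A_k$ and let $\gamma$ be admissible. Then $\Pi_kE_\gamma(\cdot,\lambda)w=0$ for some nonzero $w\in\mc H_k$.
\end{lemma}

\begin{proof}
Let $\gamma_\tau(s)=s+\tau h(s)$. For $\tau$ on the segment $[0,\I]$, the quantity $\langle m\rangle^{-1}|\lambda+\I m\Omega(\gamma_\tau(s))|$ has a positive lower bound. The same is then true on a connected open neighborhood $\mc U\subset\{|\tau|<2\}$ of the segment. On $\mc U$ the operators $\Pi_kG_{\gamma_\tau}$ and $\Pi_kK_{\gamma_\tau}$ on $\mc H_k$ depend holomorphically on $\tau$. The first is invertible by \eqref{eq:accretive}.

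The second is compact. Indeed, it preserves each Fourier mode $e^{\I m\theta}$, and its norm on that mode tends to zero as $|m|\to\infty$. On a fixed mode we have $\|\partial_sw^1\|\leq(|m|+|k|)\|w\|$ for $w\in\mc H_k$, so the map $w\mapsto w^1$ is compact. By \eqref{eq:K}, every term of $(K_{\gamma_\tau}w|f)$ contains $w^1$ or $f^1$ as a factor.

For small real $\tau$, the map $w\mapsto\tilde w:=Q^{-1}(w\circ\gamma_\tau)$ is a bijection of $\mc H_k$. A change of variables gives $(E_{\gamma_\tau}\tilde w|\tilde f)=(Ew|f)$. By Lemma \ref{lem:BS}, the operator $\Pi_kE_{\gamma_\tau}$ has a nontrivial kernel in $\mc H_k$ for all these $\tau$. By the analytic Fredholm theorem, the set of $\tau\in\mc U$ with nontrivial kernel is either discrete or all of $\mc U$. It therefore contains $\tau=\I$.
\end{proof}

\begin{lemma}
\label{lem:bounded}
Fix $\eps$ and $\delta_0>0$. The eigenvalues $\lambda\in\mc Q$ of $A_k$ with $\Re\lambda\geq\delta_0$ are bounded uniformly in $k\in\R$.
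\end{lemma}

\begin{proof}
On every admissible contour we have $|\zeta(\gamma(s))|\leq C(1-|s|)$. By \eqref{eq:denom} there is $s_0<1$, independent of $\gamma$ and $\lambda$, such that $\|K_\gamma(s,\lambda)\|\leq c_0/2$ for $|s|\geq s_0$. Choose an admissible contour with $h>0$ on $[-s_0,s_0]$. On that interval,
\[
|\lambda+\I m\Omega(\gamma(s))|\geq\max\{C^{-1}|m|,\ |\lambda|-C|m|\}.
\]
This tends to infinity with $|\lambda|$, uniformly in $m$. So for large $|\lambda|$ we have $\|K_\gamma(s,\lambda)\|\leq c_0/2$ for all $s$. By \eqref{eq:accretive} and Lemma \ref{lem:deform}, such a $\lambda$ is not an eigenvalue.
\end{proof}

\subsection{Large axial wave numbers}

\begin{proposition}
\label{prop:limit}
Fix $\eps$. Let $|k_j|\to\infty$, let $\lambda_j\in\mc Q$ be an eigenvalue of $A_{k_j}$, and suppose that $\lambda_j\to\lambda\in\mc Q$. Then for every admissible contour $\gamma$ there are $s\in(-1,1)$ and $\eta\in\R$ such that $e^{2\pi\lambda/\Omega(a)}$ is a multiplier of \eqref{eq:Hill} with
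\begin{equation}
\label{eq:axi}
a=\gamma(s),\qquad\xi=\eta/\gamma'(s).
\end{equation}
\end{proposition}

\begin{proof}
We write $\mc E=E_\gamma(\cdot,\lambda)$, often omit the index $j$, and pass to subsequences freely. By Lemma \ref{lem:deform} there are unit vectors $w\in\mc H_k$ with $\|\Pi_k\mc Ew\|\to0$.

\emph{Step 1: localization.} For a real smooth function $\chi(s)$, the map
\[
I_\chi w:=\chi w+\tfrac{\I}{k}\chi'w^1e_3
\]
preserves $\mc H_k$. Choose a partition of unity $\sum_l\chi_l^2=1$ whose supports have length $O(|k|^{-1/2})$ and which satisfies $\sum_l|\chi_l'|^2\leq C|k|$. Then $\sum_l\|I_{\chi_l}w\|^2\to1$. Let $f_l\in\mc H_k$ with $\sum_l\|f_l\|^2\leq1$. Since $\mc E$ commutes with $\chi_l$, the Cauchy-Schwarz inequality gives
\[
\sum_l(\mc EI_{\chi_l}w|f_l)=\Big(\mc Ew\,\Big|\sum_lI_{\chi_l}f_l\Big)+O(|k|^{-1/2}).
\]
The sum on the right is bounded in $\mc H_k$, so the whole expression tends to zero uniformly in $(f_l)$. Thus $\sum_l\|\Pi_k\mc EI_{\chi_l}w\|^2\to0$. We replace $w$ by a suitable normalized $I_{\chi_l}w$. We may then assume that the supports shrink to a circle $\{s\}\times\T$. By norm continuity,
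\[
\|\Pi_k\mc E(s)w\|\to0,
\]
where the first argument of $\mc E$ is now frozen. If $s=\pm1$, then $\mc E(s)=G_\gamma(s)$, and testing with $w$ contradicts \eqref{eq:accretive}. Hence $|s|<1$.

\emph{Step 2: Fourier transform.} Extend $w$ by zero to $\R\times\T$, and fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $s$. If $f\in L^2(\R\times\T;\C^3)$ satisfies the divergence condition, then $I_\chi f\in\mc H_k$, and $I_\chi f=f$ near $\{s\}\times\T$. Consequently $(\mc E(s)w|f)=o(1)\|f\|$ for all such $f$.

Take the Fourier transform in the first variable, with dual variable $k\eta$. The divergence condition then holds separately for each $\eta$. By Plancherel's theorem there are $\eta_j\in\R$ and unit vectors $W_j$ in
\[
\mc F_j:=\big\{W\in L^2(\T;\C^3):\ \eta_jW^1+(\I k_j)^{-1}\partial_\theta W^2+W^3=0\big\}
\]
such that the orthogonal projection of $\mc E(s)W_j$ onto $\mc F_j$ tends to zero.

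\emph{Step 3: passage to the limit.} We may assume that $W_j\to W$ weakly and that $n_j:=(\eta_j,0,1)/\langle\eta_j\rangle\to n$. The constraint gives $n\cdot W=0$. Since $(\mc E(s)W_j|W_j)\to0$ and $K_\gamma(s,\lambda)$ is compact, \eqref{eq:accretive} yields $\|K_\gamma(s,\lambda)W\|\geq c_0$. In particular, $W\neq0$.

For smooth $f$ with $n\cdot f=0$, the functions
\[
f-\big(n_j\cdot f+(\I k_j\langle\eta_j\rangle)^{-1}\partial_\theta f^2\big)n_j
\]
belong to $\mc F_j$ and converge to $f$ in $L^2$. Hence $(\mc E(s)W|f)=0$. This means that $\mc E(s)W$ is pointwise a multiple of $n$.

If $n=\pm e_1$, then $W^1=0$, so $(K_\gamma W|W)=0$ by \eqref{eq:K}. As $(\mc E(s)W|W)=0$, this contradicts \eqref{eq:accretive}. So $n$ is a multiple of $(\eta,0,1)$ for some $\eta\in\R$. Now $Q(s)W$ satisfies \eqref{eq:symbol} with the parameters \eqref{eq:axi}. Since $\Re(V^{-2}+\xi^2)>0$, Lemma \ref{lem:Hill} applies.
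\end{proof}

\section{Exclusion of eigenvalues}

\subsection{Choice of the contour}

\begin{proposition}
\label{prop:contour}
Let $\delta_1>0$ and let $\eps>0$ be sufficiently small. For every $\lambda\in\mc Q$ with $\Re\lambda\geq\delta_1\eps$ there is an admissible contour such that $e^{2\pi\lambda/\Omega(a)}$ is not a multiplier of \eqref{eq:Hill} for any parameters of the form \eqref{eq:axi}.
\end{proposition}

\begin{proof}
Suppose that this fails along sequences $\eps_j\to0$ and $\lambda_j$. We may assume that
\[
\nu:=\lim_{j\to\infty}(-\Im\lambda_j)\in[0,\infty]
\]
exists. Let $g\in C_c^\infty(-1,1)$ be nonnegative. It will be chosen in Step 3, depending only on $\nu$ and $\delta_1$. For large $j$ the contour $s+\I\eps_jg(s)$ is admissible. So there are $s_j$ and $\eta_j$, with associated parameters $a_j$ and $\xi_j$, for which $e^{2\pi\lambda_j/\Omega(a_j)}$ is a multiplier.

\emph{Step 1: normalization.} Put $q=(1+V_0(a)^2\xi^2)^{-1/2}$. After multiplication by $q^2V_0^2$, Eq.~\eqref{eq:Hill} becomes
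\begin{equation}
\label{eq:Hill2}
\partial_\theta(p_1\partial_\theta Y)+q^2\rho(a)^2p_2Y=0,
\end{equation}
where
\[
p_1=1+q^2(V_0^2V^{-2}-1),\qquad p_2=\frac{\kappa V_0^2\Omega_0}{V\Omega^2}.
\]
The functions $p_1,p_2$ are holomorphic in $(a,q,\eps)$ near $[-1,1]\times[0,1]\times\{0\}$. They are real for real arguments and equal to $1$ for $\eps=0$.

Let $q_j$ be the value of $q$ at $(a_j,\xi_j)$, and let $\tilde q_j=(1+V_0(s_j)^2\eta_j^2)^{-1/2}\in(0,1]$. Uniformly in $\eta_j$,
\begin{equation}
\label{eq:q}
q_j=\tilde q_j\Big[1+\I\eps_j(1-\tilde q_j^2)\big(g'-gV_0'/V_0\big)(s_j)+O(\eps_j^2)\Big].
\end{equation}
Along a subsequence, $s_j\to s\in[-1,1]$ and $q_j\to q\in[0,1]$. We have $q\rho(s)\leq\frac12$, with equality only for $(s,q)=(a_*,1)$. Put $\iota=1$ in the case of equality and $\iota=0$ otherwise.

\emph{Step 2: the multipliers.} We claim that the multipliers can be written as $e^{\pm2\pi\I\mu_j}$, where $\mu_j\to q\rho(s)$ and
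\begin{equation}
\label{eq:claim}
\limsup_{j\to\infty}\big|\eps_j^{-1}\Im(\Omega(a_j)\mu_j)-\Theta\big|\leq C_0\iota.
\end{equation}
Here $C_0$ is independent of $g$, and
\[
\Theta:=q\Big[(\Omega_0\rho)'g+(1-q^2)\Omega_0\rho\,\big(g'-gV_0'/V_0\big)\Big](s).
\]
We set $\Theta=0$ if $s$ lies outside the support of $g$.

Suppose first that $\iota=0$. Regard $z=q^2\rho^2$ in \eqref{eq:Hill2} as an independent parameter. The monodromy matrix has determinant $1$, and its trace is $2$ when $z=0$. The trace thus has the form $2-4z\Phi$, where $\Phi$ is holomorphic and real for real arguments. For $\eps=0$ we have $\Phi=\sin^2(\pi\sqrt z)/z$, which is positive on $[0,\frac14]$. Near the limit point we can therefore take
\[
\mu=\pi^{-1}\arcsin\big(q\rho(a)\sqrt\Phi\big).
\]
If $s=\pm1$, then $a_j$, $q_j$, and $\mu_j$ are real for large $j$, and \eqref{eq:claim} is immediate. If $|s|<1$, then $\Omega\mu$ is holomorphic in $(a,q,\eps)$ near the limit point. It is real for real arguments and equals $\Omega_0(a)q\rho(a)$ for $\eps=0$. Taylor expansion about the real parts of $(a_j,q_j,\eps_j)$, together with \eqref{eq:q}, gives \eqref{eq:claim}.

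Now suppose that $\iota=1$. In the unknowns $Y$ and $p_1\partial_\theta Y/(q_j\rho(a_j))$, Eq.~\eqref{eq:Hill2} is a first-order system with matrix $q_j\rho(a_j)J+O(\eps_j)$. Its monodromy matrix is an $O(\eps_j)$ perturbation of the normal matrix $\exp(2\pi q_j\rho(a_j)J)$. So we can take $\mu_j=q_j\rho(a_j)+O(\eps_j)$, and then
\[
\Omega(a_j)\mu_j=\Omega_0(a_j)q_j\rho(a_j)+O(\eps_j).
\]
These errors are uniform on a fixed complex neighborhood of $(a_*,1)$, so their constants do not depend on $g$. The imaginary part of the main term is $\eps_j\Theta+o(\eps_j)$. This proves the claim.

By the choice of $s_j$ and $\eta_j$ there are integers $m_j$ with
\[
\I\lambda_j=\Omega(a_j)(m_j\pm\mu_j).
\]
We may assume that the sign is fixed. Taking real parts shows that $m_j\geq0$ for large $j$. Taking imaginary parts and using \eqref{eq:claim} gives
\begin{equation}
\label{eq:key}
\delta_1\leq\limsup_{j\to\infty}\frac{m_j\Im\Omega(a_j)}{\eps_j}\pm\Theta+C_0\iota.
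\end{equation}
If $\nu=\infty$, then $m_j\to\infty$. If $\nu<\infty$, we may assume that $m_j=m$ is constant. In that case
\begin{equation}
\label{eq:key2}
\nu=\Omega_0(s)\big(m\pm q\rho(s)\big),\qquad\delta_1\leq m\Omega_0'(s)g(s)\pm\Theta+C_0\iota.
\end{equation}

\emph{Step 3: choice of $g$.} There are three cases.

\smallskip
\noindent(a) \emph{Infinite frequency: $\nu=\infty$.} Choose $g$ with $g(a_*)>0$ and so small that $|\Theta|\leq\delta_1/2$ for all $(s,q)$. By \eqref{eq:ImOmega}, the first term on the right of \eqref{eq:key} is nonpositive, and it equals $-\infty$ if $\iota=1$. So \eqref{eq:key} is false.

\smallskip
\noindent(b) \emph{Nonresonant frequency: $\nu<\infty$ and $\nu/\Omega_0(a_*)\notin\Z+\frac12$.} Choose $g=0$. The first relation in \eqref{eq:key2} forces $\iota=0$. The second then gives $\delta_1\leq0$, which is false.

\smallskip
\noindent(c) \emph{Resonant frequency: $\nu/\Omega_0(a_*)\in\Z+\frac12$.} Here $\nu>0$. Since $0\leq\rho\leq\frac12$, the first relation in \eqref{eq:key2} implies
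\[
\tfrac q2\geq q\rho(s)=\operatorname{dist}\big(\nu/\Omega_0(s),\Z\big)\geq\tfrac12-C|s-a_*|.
\]
Thus $1-q^2\leq C|s-a_*|$. The same relation gives
\[
m\Omega_0'g\pm\Theta=\Big(\nu\frac{\Omega_0'}{\Omega_0}\pm q\Omega_0\rho'\Big)g\pm q(1-q^2)\Omega_0\rho\,\Big(g'-g\frac{V_0'}{V_0}\Big).
\]
Recall that $\nu\Omega_0'<0$ and $\rho'(a_*)=0$. Hence there are an open interval $\mc I\subset(-1,1)$ containing $a_*$ and constants $c_1,C_1>0$, depending only on $\nu$, such that \eqref{eq:key2} implies
\begin{equation}
\label{eq:key3}
\delta_1\leq-2c_1g(s)+C_1|s-a_*||g'(s)|+C_0\iota
\end{equation}
whenever $g$ is supported in $\mc I$.

Fix a nonnegative $\chi\in C_c^\infty(\mc I)$ equal to $1$ near $a_*$, and take $g=\chi g_\tau$ with
\[
g_\tau(s):=\frac{C_0}{c_1}\big(1+\tau^2(s-a_*)^2\big)^{-c_1/(2C_1)}.
\]
Then $C_1|s-a_*||g_\tau'|\leq c_1g_\tau$ and $c_1g(a_*)=C_0$. As $\tau\to\infty$, the function $g_\tau$ tends to zero uniformly on the support of $\chi'$. Choose $\tau$ so large that $C_1|s-a_*||\chi'|g_\tau\leq\delta_1/2$ everywhere. The right-hand side of \eqref{eq:key3} is now at most
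\[
-c_1g(s)+\tfrac12\delta_1+C_0\iota\leq\tfrac12\delta_1,
\]
because $\iota=1$ only if $s=a_*$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:modes}}
Put $\delta_1=c_*\delta$, with $c_*$ from Proposition \ref{prop:res}. Fix $\eps>0$ so small that Propositions \ref{prop:res} and \ref{prop:contour} and Lemma \ref{lem:planar} below apply.

Suppose that there were eigenvalues $\lambda_j$ of $A_{k_j}$ with $|k_j|\to\infty$ and $\Re\lambda_j\geq\delta_1\eps$. After complex conjugation we may assume that $\lambda_j\in\mc Q$. By Lemma \ref{lem:bounded}, a subsequence converges to some $\lambda\in\mc Q$ with $\Re\lambda\geq\delta_1\eps$. For this $\lambda$, Propositions \ref{prop:limit} and \ref{prop:contour} contradict each other. Hence there is $k_0$ such that $A_k$ has no eigenvalue with $\Re\lambda\geq\delta_1\eps$ when $|k|\geq k_0$. By Lemma \ref{lem:planar}, the same holds for $k=0$.

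Finally, divide $\psi$ by the number $\Re\lambda_*\geq c_*\eps$ from Proposition \ref{prop:res}. This divides $\lambda_*$ and all the operators $A_k$ by the same number. Since $\delta_1\eps/\Re\lambda_*\leq\delta$, both assertions follow. \qed

\appendix

\section{Perturbations independent of the axial variable}

\noindent For $k=0$ the eigenvalue problem is a perturbation of Rayleigh's equation for a profile close to Couette flow, and a direct estimate suffices. Put $Z(a):=-\frac12R^2\Omega(a)$. For $\eps=0$ we have $G_{12}=0$, so $1/G_{11}=V_0^2/\Omega_0$. By \eqref{eq:circ} and $\beta\leq\frac17$, the inequalities
\begin{equation}
\label{eq:numbers}
Z'\geq0.9,\qquad|Z''|\leq0.2,\qquad1/G_{11}\geq0.9R
\end{equation}
hold if $R$ is large and then $\eps$ is small.

\begin{lemma}
\label{lem:planar}
If \eqref{eq:numbers} holds, then $A_0$ has no eigenvalue with $\Re\lambda>0$.
\end{lemma}

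\begin{proof}
We first show that, for $\phi\in H_0^1(-1,1)$ and $z\in\C\setminus\R$,
\begin{equation}
\label{eq:Cauchy}
\Big|\int_{-1}^1\frac{a|\phi(a)|^2}{Z(a)-z}\,da\Big|\leq5\|\phi'\|^2.
\end{equation}
Let $\|\phi'\|=1$, so that $|\phi(a)|^2\leq\frac12(1-a^2)$. The function $p=a|\phi|^2$ then satisfies $\|p\|\leq0.3$ and $\|p'\|\leq\sqrt2$. Define $f(Z(a))=p(a)/Z'(a)$ and extend $f$ by zero to $\R$. By \eqref{eq:numbers},
\[
\|f\|^2\leq0.1,\qquad\|f'\|\leq0.9^{-3/2}\sqrt2+0.2\cdot0.9^{-5/2}\cdot0.3<1.75.
\]
So $\|f\|_{H^1}<2$. For $\pm\Im z>0$ we have $(x-z)^{-1}=\pm\I\int_0^\infty e^{\mp\I t(x-z)}dt$. Since $f$ is real, this gives
\[
\Big|\int_\R\frac{f(x)}{x-z}\,dx\Big|\leq\int_0^\infty|\hat f(t)|\,dt\leq\frac{\pi}{\sqrt2}\|f\|_{H^1}<5,
\]
where $\hat f(t)=\int_\R e^{-\I tx}f(x)dx$. This proves \eqref{eq:Cauchy}.

Now let $\Re\lambda>0$, and let $w\in\mc H_0$ satisfy $\Pi_0Ew=0$. Expand $w=\sum_mw_m(a)e^{\I m\theta}$. The constraint gives $w_0^1=0$. For $m\neq0$ it gives $w_m^1=-\I m\phi_m$ and $w_m^2=\phi_m'$ with $\phi_m\in H_0^1(-1,1)$. By \eqref{eq:K} and one integration by parts,
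\[
(Kw|w)=\sum_{m\neq0}\int_{-1}^1\frac{\I m\zeta'|\phi_m|^2}{\lambda+\I m\Omega}\,da
=\beta R\sum_{m\neq0}\int_{-1}^1\frac{a|\phi_m|^2}{Z-z_m}\,da,
\]
where $z_m=-\I\lambda R^2/(2m)\notin\R$. Thus $|(Kw|w)|\leq\frac57R\|w^2\|^2$. On the other hand, \eqref{eq:G} implies that $Gw\cdot\overline w\geq|w^2|^2/G_{11}$ pointwise. Consequently,
\[
0.9R\|w^2\|^2\leq(Gw|w)=-(Kw|w)\leq\tfrac57R\|w^2\|^2.
\]
It follows that $w^2=0$, then that $(Gw|w)=0$, and so $w=0$. The assertion now follows from Lemma \ref{lem:BS}.
\end{proof}

\end{document}
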